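\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\title[Well-rounded lattices and Davenport's conjecture]{Well-rounded lattices and a conjecture of Davenport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cov}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\spann}{span}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\WR}{{\rm WR}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\calV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

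\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $\lambda_1,\dots,\lambda_n$ be the successive minima of a unimodular lattice with respect to a norm on $\R^n$. A conjecture of Davenport from 1946 says that their product is largest on a well-rounded lattice. This is known for $n\le 3$. We prove that it is false for every $n\ge 4$, and that it can fail by a factor exponential in $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_n:=\SL_n(\R)/\SL_n(\Z)$ be the space of lattices of covolume one, and let $K\subseteq\R^n$ be a symmetric convex body, that is, the unit ball of a norm. The successive minima of a lattice $\Lambda$ are
\[\lambda_i(\Lambda):=\min\{\lambda>0:\dim\spann(\Lambda\cap\lambda K)\ge i\}.\]
We write $\WR_n\subseteq X_n$ for the set of \emph{well-rounded} lattices, those with $\lambda_1=\dots=\lambda_n$. A lattice is \emph{admissible} if it has no nonzero point in $\inte K$, and the \emph{critical determinant} $\Delta(K)$ is the least covolume of an admissible lattice. The following conjecture goes back to Davenport \cite{D}; see \cite[\S 18]{GL} and the survey \cite{AH}.

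\begin{conj}\label{conj}
For every symmetric convex body $K\subseteq\R^n$ and every lattice $\Lambda$,
\[\lambda_1(\Lambda)\cdots\lambda_n(\Lambda)\,\Delta(K)\le\cov\Lambda.\]
\end{conj}

Minkowski's first theorem says that $\Delta(K)\ge 2^{-n}\vol K$. The conjecture thus asks for his second theorem with the best constant one could hope for, for each body separately.

The minimum defining $\Delta(K)$ exists by Mahler's compactness criterion. A lattice attaining it is well-rounded, since otherwise it could be contracted in a direction transversal to its shortest vectors. Hence the maximum of $\lambda_1\cdots\lambda_n$ on $\WR_n$ is $1/\Delta(K)$, and Conjecture~\ref{conj} states that the \emph{anomaly}
\[\alpha(K):=\frac{\sup_{X_n}\lambda_1\cdots\lambda_n}{\max_{\WR_n}\lambda_1\cdots\lambda_n}\]
always equals $1$.

Minkowski \cite{Mi} proved the inequality for $n=2$ and for ellipsoids, and for bodies that tile space by a lattice it is his second theorem. Woods \cite{W} proved it for $n=3$. Rogers \cite{R} and Chabauty \cite{Ch} showed that
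\begin{equation}\label{eq:RC}
\alpha(K)\le 2^{(n-1)/2}.
\end{equation}
This bound does not use convexity, and Chabauty \cite{Ch} and Mahler \cite{Ma} showed that it is optimal for nonconvex sets. To our knowledge, no convex body with $\alpha(K)>1$ was known.

For the Euclidean norm, Minkowski's proof applies to the lattice a matrix that is diagonal in a suitable orthonormal basis. Moving along a diagonal orbit to a well-rounded lattice is also the first step of the Remak--Davenport approach to Minkowski's conjecture on inhomogeneous linear forms. Following McMullen \cite{Mc}, Solan \cite{So} proved that this step is always possible: for every norm, every diagonal orbit in $X_n$ meets $\WR_n$. One may then ask how much the passage to $\WR_n$ achieves. In the inhomogeneous problem, Regev, Shapira, and Weiss \cite{RSW} showed that well-rounded lattices need not satisfy the covering bound conjectured by Woods. Our result concerns the homogeneous problem, where Conjecture~\ref{conj} predicts that passing to $\WR_n$ costs nothing.

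\begin{thm}\label{thm:main}
There is $c>0$ such that for every $n\ge4$ there is a symmetric convex body $K\subseteq\R^n$ with $\alpha(K)\ge e^{cn}$.
\end{thm}

Together with \cite{Mi} and \cite{W}, this shows that Conjecture~\ref{conj} holds exactly for $n\le3$. Together with \eqref{eq:RC}, it shows that the largest anomaly of a convex body is $e^{\Theta(n)}$. Our value of $c$ is very small, and we do not determine the true exponent.

Theorem~\ref{thm:main} follows at once from the next two statements, whose proofs are independent.

\begin{thm}\label{thm:all}
For every $n\ge4$ there is a symmetric convex body $K\subseteq\R^n$ with $\alpha(K)>1$.
\end{thm}

\begin{thm}\label{thm:large}
For every sufficiently large $n$ there is a symmetric convex body $K\subseteq\R^n$ with $\alpha(K)\ge\exp(2\cdot10^{-8}n)$.
\end{thm}

In both proofs the lattice is chosen first. The body is then fitted around it, so that it bulges into the gaps between lattice points. The main difficulty is the lower bound on $\Delta(K)$, which is a statement about all lattices. For Theorem~\ref{thm:all} we perturb a prism whose lattice tilings can be classified. For Theorem~\ref{thm:large} we choose the bulges at random.

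\section{Proof of Theorem \ref{thm:all}}

Fix $n\ge4$. In this section implied constants may depend on $n$. Throughout the paper $|\cdot|$ is the Euclidean norm and $[n]:=\{1,\dots,n\}$.

{\bf The prism.}
Let $\one:=(1,\dots,1)$ and $U:=\one^\perp$. We write points of $\R^n$ as $y+x\one$ with $y\in U$, and call $x$ the \emph{height}. Let $L$ be the orthogonal projection of $\Z^n$ to $U$. The letters $I,J$ denote nonempty proper subsets of $[n]$, and $u_I\in L$ is the projection of the indicator vector of $I$. We abbreviate $u_i:=u_{\{i\}}$ and $y_I:=\sum_{i\in I}y_i$. Then $\sum_i u_i=0$, the vectors $u_1,\dots,u_{n-1}$ form a basis of $L$, and $\langle u_I,y\rangle=y_I$ for $y\in U$.

Let $\E_j$ denote the average over all $I$ of size $j$. By symmetry,
\begin{equation}\label{eq:eutaxy}
\E_j\, u_I\otimes u_I=\frac{j(n-j)}{n(n-1)}\,{\rm Id}_U.
\end{equation}

Define
\[P:=\{y\in U: y_I\le|u_I|^2\text{ for all }I\},\qquad \Pi:=P+[-1,1]\one.\]
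The polytope $\frac12P$ is the permutohedron, which is the Voronoi cell of $L=A_{n-1}^*$; see \cite[Chapter 21]{CS}. We use the following standard facts about it. It has one facet for each $I$, and this facet is symmetric about $\frac12u_I$. Each face of codimension two is the intersection of two facets whose sets are nested.

The translates of $\frac12\Pi$ by $\Z^n$ tile $\R^n$, so $\vol\Pi=2^n$.

The vector $u_J$ is positive on $J$ and negative off $J$. Therefore
\begin{equation}\label{eq:strict}
\langle u_J,u_I\rangle<|u_J|^2\qquad\text{for }I\ne J.
\end{equation}
Every nonzero $u\in L$ is a sum $u_{I_1}+\dots+u_{I_l}$ with $I_1\subseteq\dots\subseteq I_l$, and nested sets give positive inner products. If $l\ge2$ then $\langle u_{I_1},u\rangle>|u_{I_1}|^2$. Hence the only points of $L$ in $P$ are $0$ and the $u_I$.

{\bf Lattice tilings.}
The next lemma is proved by looking at the belts of a tile, as in the theory of Venkov and McMullen \cite{McP}.

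\begin{lem}\label{lem:tilings}
Let $\Gamma$ be admissible for $\Pi$, with $\cov\Gamma\le1$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] All points of $\Gamma$ have integer height.
\item[(b)] There is a homomorphism $h^*:L\to\R$ such that
\[\Gamma=\{u+x\one:u\in L,\ x\in h^*(u)+\Z\}.\]
\end{enumerate}
\end{lem}

\begin{proof}
The body $T:=\frac12\Pi$ has volume $1$, and its $\Gamma$-translates have disjoint interiors. So $\cov\Gamma=1$, and the translates tile $\R^n$.

Let $F=F_0+[-\frac12,\frac12]\one$ be the facet of $T$ with outer normal $u_I$. The opposite facet is $F-u_I$. Suppose that a tile $T+\gamma\neq T$ meets $F$ in a set of dimension $n-1$. It does so along its facet $F':=F+\gamma-u_I$. Write $\gamma-u_I=t+x\one$ with $t\in U$, and note that $|x|<1$. We claim that $t=0$.

Assume that $t\ne0$. Then the relative interior of $F_0+t$ meets the relative boundary of $F_0$. So there is a set $J$, nested with $I$, with the following property: the $(n-2)$-dimensional face $G$ of $T$ with normals $u_I,u_J$ has a relatively open piece inside the relative interior of $F'$. Choose a point $o$ in this piece that avoids every face of every tile whose affine hull does not contain $G$.

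Let $H$ be the orthogonal projection of $T$ to the plane $\spann(u_I,u_J)$. This plane contains the six facet normals $\pm u_I,\pm u_J,\pm(u_I-u_J)$. So $H$ is a symmetric polygon with at least six edges, and the angles at two adjacent vertices of $H$ add up to more than $\pi$.

By the choice of $o$, the tangent cones at $o$ of the tiles containing $o$ are the preimages of tangent cones of $H$, and these planar cones tile the plane. The tile $T+\gamma$ gives the half-plane $\langle u_I,\cdot\rangle\ge0$, and $T$ gives the cone at a vertex. The opposite half-plane therefore contains at least two vertex cones with disjoint interiors. Only the two endpoints of the edge with normal $u_I$ have their cones in that half-plane, and their angles add up to more than $\pi$. This contradiction proves the claim.

Thus $F$ is covered by tiles of the form $T+u_I+x\one$. Either $x=0$ occurs, or two values of $x$ differ by $1$.

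If the first alternative holds for every $I$, then $L\subseteq\Gamma$. Since $\Gamma\cap U$ is admissible for $P$, it equals $L$, and $\cov\Gamma=1$ gives (a). Otherwise $\Gamma$ contains $\one$, together with vectors $u_i+h_i^*\one$ for $i<n$. These vectors generate a lattice of covolume $1$, which gives (b).
\end{proof}

{\bf Heights modulo one.}
Put $r:=\lfloor n/2\rfloor$. The assumption $n\ge4$ ensures that $2\le r\le n-2$.

\begin{lem}\label{lem:phases}
Let $t_1,\dots,t_n$ be real numbers whose sum is an integer, and let $d_I:=\dist(t_I,\frac12+\Z)$. Assume that
\[\E_r\,d_I^2\le\left(\frac12-\frac rn\right)^2.\]
Then there is $p\in[n-1]$ such that $t_i\equiv p/n \pmod 1$ for all $i$, and $rp/n\notin\Z$.
\end{lem}

\begin{proof}
If $n$ is even then $t_I\equiv\frac12$ for all $I$ of size $r$. Comparing sets that differ in one element shows that all the $t_i$ are congruent, and the claim follows.

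Let $n=2r+1\ge5$, and assume as we may that $|t_i|\le\frac12$. For every partition $[n]=\{i\}\cup I\cup J$ with $\#I=\#J=r$ we have $|t_i|\le d_I+d_J$. Averaging gives
\begin{equation}\label{eq:l1}
\sum_i|t_i|\le 2n\,\E_r\,d_I\le 2n\,(\E_r\,d_I^2)^{1/2}\le1.
\end{equation}
Suppose that $\sum t_i=0$. By \eqref{eq:eutaxy},
\[\E_r\,t_I^2=\frac{n+1}{4n}\sum_it_i^2\le\frac3{10}\cdot\frac12=0.15.\]
On the other hand $\E_r|t_I|\ge\frac12-\E_r\,d_I\ge0.4$, a contradiction.

Hence $\sum t_i=\pm1$, and equality holds throughout \eqref{eq:l1}. Then $d_I=\frac1{2n}$ for all $I$ of size $r$, so $|t_i|\le\frac1n$ for all $i$. It follows that the $t_i$ all equal $\frac1n$ or all equal $-\frac1n$.
\end{proof}

{\bf The perturbation.}
Let $\eta>0$ be small, and put $\theta:=1-\eta$ and $\eps:=\eta^2$. Let $s>0$ be a constant, to be fixed in a moment. For $I$ of size $j$ define
\[\tau_I(x):=\begin{cases}
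s\,(x-\theta/n) & j=1,\\
(\theta j/n-x)\,(x+\theta(n-j)/n) & 2\le j\le n-2,\\
s\,(-x-\theta/n) & j=n-1.
\end{cases}\]
These functions are concave, and $\tau_{[n]\setminus I}(x)=\tau_I(-x)$. Therefore
\[K_\eta:=\{y+x\one:\ |x|\le1,\ \ y_I\le|u_I|^2+\eps\tau_I(x)\text{ for all }I\}\]
is a symmetric convex body. It tends to $\Pi$ as $\eta\to0$.

Let $P_\eta:=K_\eta\cap U$. To first order in $\eps$, the difference $\vol P_\eta-\vol P$ is a combination of the numbers $\eps\tau_I(0)$ with fixed positive coefficients. As $\eta\to0$, the number $\tau_I(0)$ tends to $j(n-j)/n^2$ if $2\le j\le n-2$, and to $-s/n$ otherwise. So we can fix $s>0$ and $c_0>0$ such that for all small $\eta$,
\begin{equation}\label{eq:section}
\vol P_\eta\ge(1+c_0\eps)\vol P.
\end{equation}

Our lattice is $\Z^n$, compressed along $\one$:
\[\Lambda_\eta:=\{y+\theta x\one:\ y+x\one\in\Z^n\}.\]

\begin{lem}\label{lem:planted}
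For small $\eta$, the successive minima of $\Lambda_\eta$ with respect to $K_\eta$ satisfy $\lambda_1\cdots\lambda_n\ge\theta=\cov\Lambda_\eta$.
\end{lem}

\begin{proof}
For small $\eta$, a point of $\Lambda_\eta\cap K_\eta$ projects to $0$ or to some $u_I$. The points above $u_I$ have heights in $\theta(j/n+\Z)$, where $j=\#I$.

If $2\le j\le n-2$ then $\tau_I\le0$ at all these heights. If $j=1$ then $\tau_I\le0$ at those that are smaller than $1$, because $\theta(1+1/n)\ge1$. The case $j=n-1$ is symmetric.

Hence $\Lambda_\eta\cap\inte K_\eta=\{0,\pm\theta\one\}$, so $\lambda_1=\theta$ and $\lambda_2\ge1$.
\end{proof}

By Lemma~\ref{lem:planted} we have $\alpha(K_\eta)\ge\Delta(K_\eta)$. Theorem~\ref{thm:all} therefore follows from the next proposition.

\begin{prop}\label{prop:critical}
For all sufficiently small $\eta$ we have $\Delta(K_\eta)>1$.
\end{prop}

\begin{proof}
Assume to the contrary that along a sequence $\eta\to0$ there are lattices $\Gamma_\eta$, admissible for $K_\eta$, with $\cov\Gamma_\eta\le1$. By Mahler's criterion we may assume that $\Gamma_\eta\to\Gamma$. The limit satisfies the assumptions of Lemma~\ref{lem:tilings}, and we treat the two cases in turn. Asymptotic notation refers to this sequence.

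\medskip
{\em Case} (a).
The functions $\tau_I$ are uniformly Lipschitz on $[-1,1]$. So there is a constant $C$ such that the section of $K_\eta$ at height $x$ contains $(1-C\eps|x|)P_\eta+x\one$. Fix a small $\delta>0$ and define
\begin{gather*}
\omega(x):=1-C\eps\max\left\{\delta,\frac{|x|-1+2\delta}{\delta}\right\},\\
K':=\{y+x\one:|x|\le1,\ y\in\omega(x)P_\eta\}.
\end{gather*}
Since $\omega$ is even and concave, $K'$ is a symmetric convex body.

For small $\eta$, every point of $\Gamma_\eta\cap K'$ has height within $\delta$ of $\{0,\pm1\}$. At such heights $\omega(x)\le1-C\eps|x|$. Hence $\Gamma_\eta$ is admissible for $K'$.

We have $\int_{-1}^1(1-\omega)=O(\eps\delta)$, with a constant independent of $\delta$. By \eqref{eq:section},
\[\vol K'\ge2^n(1+c_0\eps)(1-O(\eps\delta))>2^n\]
if $\delta$ was chosen small enough. This contradicts Minkowski's first theorem.

\medskip
{\em Case} (b).
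Choose a basis of $\Gamma_\eta$ that tends to the basis $\one$, $u_i+h^*(u_i)\one$ $(i<n)$ of $\Gamma$. Write its first vector as $\ell(\one+\xi)$ with $\xi\in U$, and decompose the others along $U\oplus\R(\one+\xi)$. This gives
\[\Gamma_\eta=\{u+Xu+x(\one+\xi):\ u\in L,\ x\in\ell\,(h(u)+\Z)\},\]
where $X$ is an endomorphism of $U$ and $h:L\to\R$ is a homomorphism. Here $X\to0$, $\xi\to0$, $\ell\to1$, and $h\to h^*$.

Since $\ell(\one+\xi)\notin\inte K_\eta$, we have $\ell\ge1$. Put $q_I:=\langle u_I,Xu_I\rangle$. By \eqref{eq:strict}, a lattice point with $u=u_I$ and $|x|<1$ strictly satisfies all the inequalities defining $K_\eta$, except possibly the one indexed by $I$. Admissibility therefore gives
\begin{equation}\label{eq:contact}
q_I+x\xi_I\ge\eps\tau_I(x)\qquad\text{for all }x\in\ell\,(h(u_I)+\Z)\text{ with }|x|<1.
\end{equation}

\emph{Step 1: the size of the deformation.}
Let $a_I\in[0,1)$ be the fractional part of $h(u_I)$. Give the heights
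\[x_I^+:=\ell a_I,\qquad x_I^-:=\ell(a_I-1)\]
the weights $1-a_I$ and $a_I$ respectively, so that their mean is $0$. Let $\bar\tau_I$ be the corresponding mean of $\tau_I$.

If one of the two heights has absolute value at least $1$, then its weight is at most $\ell-1$, and both sides of \eqref{eq:contact} are $o(1)$ there. So averaging \eqref{eq:contact} gives in all cases
\begin{equation}\label{eq:mean}
q_I\ge\eps\bar\tau_I-o(\ell-1).
\end{equation}

Let $S$ and $S'$ be the symmetric and antisymmetric parts of $X$. In the Hilbert--Schmidt norm, $\tr X^2=\|S\|^2-\|S'\|^2$. By Taylor's formula, $\log\det({\rm Id}+X)\ge\tr X-\|S\|^2$ for small $X$. Since $\cov\Gamma_\eta=\ell\det({\rm Id}+X)\le1$, we get
\begin{equation}\label{eq:det}
\log\ell+\tr X\le\|S\|^2.
\end{equation}

Put $\sigma:=\eps+\ell-1$. By \eqref{eq:mean} every $q_I$ is at least $-O(\sigma)$. By \eqref{eq:eutaxy} their sum is a fixed positive multiple of $\tr X$, and $\tr X\le\|S\|^2$. Hence $q_I=O(\sigma+\|S\|^2)$ for all $I$. The $q_I$ with $\#I\le2$ determine $S$ linearly, and $S\to0$, so $\|S\|=O(\sigma)$.

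Now \eqref{eq:mean} and \eqref{eq:det} give $\log\ell\le O(\sigma^2)+O(\eps)+o(\ell-1)$. We conclude that
\begin{equation}\label{eq:sizes}
\ell-1=O(\eps),\qquad q_I=O(\eps),\qquad \tr X\le O(\eps^2).
\end{equation}

\emph{Step 2: the sets of size $r$ determine the limit.}
For $\#I=r$ the function $\tau_I$ is quadratic with leading coefficient $-1$, so
\begin{equation}\label{eq:taubar}
\bar\tau_I=\theta^2\,\frac{r(n-r)}{n^2}-\ell^2a_I(1-a_I).
\end{equation}
Average \eqref{eq:mean} over these $I$ and divide by $\eps$. By \eqref{eq:eutaxy} and \eqref{eq:sizes} we get $\E_r\,\bar\tau_I\le o(1)$.

We have $a_I(1-a_I)=\frac14-\dist(h(u_I),\frac12+\Z)^2$. Passing to the limit, we see that the numbers $t_i:=h^*(u_i)$ satisfy the assumption of Lemma~\ref{lem:phases}. Let $p$ be the integer it provides.

Since $rp/n\notin\Z$, for $\#I=r$ the heights $x_I^\pm$ stay in $(-1,1)$ and away from $0$. So \eqref{eq:contact} holds at both of them, which gives $\xi_I=O(\eps)$. These $u_I$ span $U$, and hence $\xi=O(\eps)$.

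\emph{Step 3: the sets of size $1$ give a contradiction.}
Let $b_i:=a_{\{i\}}-p/n$, so that $b\to0$. The sum $\sum_ia_{\{i\}}$ is an integer, so $b\in U$ for small $\eta$. Add the inequalities \eqref{eq:contact} for $I=\{i\}$ and $x=x_I^+$. By \eqref{eq:eutaxy} and $\ell\ge1$,
\begin{equation}\label{eq:single}
\tr X+\ell\,\langle b,\xi\rangle\ge\eps s\,(p-\theta).
\end{equation}
The left side is at most $o(\eps)$, so $p=1$. The right side is then $s\eps\eta$.

Let $\#I=r$. Now $a_I=r/n+b_I$ and $\E_r\,b_I=0$, so \eqref{eq:taubar} gives $\E_r\,\bar\tau_I\ge-O(\eta)$. Consider the affine function
\[A_I(x):=q_I+x\xi_I-\eps\big(\tau_I(x)+(x-x_I^+)(x-x_I^-)\big).\]
By \eqref{eq:contact} it is nonnegative on $[x_I^-,x_I^+]$. Also $A_I(0)=q_I-\eps\bar\tau_I$, so $\E_r\,A_I(0)=O(\eps\eta)$. It follows that each $A_I(0)$ is $O(\eps\eta)$, and then so is the slope of each $A_I$. This slope equals
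\[\xi_I-\eps\big(\theta(2r/n-1)-\ell(2a_I-1)\big)=\xi_I+2\eps b_I+O(\eps\eta).\]
Therefore $\xi=-2\eps b+O(\eps\eta)$, and
\[\langle b,\xi\rangle\le O(\eps\eta)\,|b|=o(\eps\eta).\]
Together with \eqref{eq:sizes} and \eqref{eq:single}, this yields $s\eps\eta\le O(\eps^2)+o(\eps\eta)$. This is impossible, because $\eps=\eta^2$.
\end{proof}

\begin{remark}
The anomaly is continuous in the Hausdorff metric. So the bodies in Theorems~\ref{thm:main} and \ref{thm:all} can be taken to be polytopes, or to be smooth and strictly convex.
\end{remark}

\section{Proof of Theorem \ref{thm:large}}

\subsection{Sketch of proof}
By Minkowski's second theorem, $\alpha(K)$ is at most the reciprocal of the lattice packing density of $K$. A body with large anomaly is therefore far from tiling, and we cannot expect to classify its good lattices. We count lattice points instead, in the following steps.

\begin{enumerate}
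\item We split $\R^n=\R^k\times\R^m$ and find polynomially many regions $R_i$, each the product of a cube and a shifted ball. Every lattice without short vectors has about as many points as expected in at least one of them.
\item We choose a lattice $\Lambda$ whose fibers over $\R^m$ are translates of $\theta\Z^k$, with $\theta$ slightly less than $1$. We take a convex body that contains all the $R_i$ and is not much larger in volume. From it we remove the nonzero fibers, using one cut for each.
\item Each cut bulges into a random gap of its fiber. An admissible lattice must then keep the $\R^k$-coordinates of nearly all its points in $R_i$ close to the fiber that was cut. These coordinates must also be $1$-separated, whereas the fiber has spacing $\theta$. This costs a constant factor in each of the $k$ coordinates.
\end{enumerate}

A random body combined with a net in the space of lattices was used for the lattice covering problem by Li and Liu \cite{LL}.

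In this section $n$ is large and implied constants are absolute. We put
\[k:=\lfloor10^{-7}n\rfloor,\qquad m:=n-k,\qquad\theta:=0.99,\qquad\rho:=1-10^{-7},\]
and write points as $(w,x)\in\R^k\times\R^m$. Let $Q:=[-\frac12,\frac12]^k$. Let $B$ be the closed unit ball of $\R^m$, and $\beta:=\vol B\le1$. Define
\[f(w):=\vol\big(Q\cap(w+Q)\big)=\prod_{j=1}^k\max\{0,1-|w_j|\}.\]

\subsection{Shifted balls}
Let $\fG$ be the set of lattices in $\R^n$ of covolume at most $1$ that have no nonzero vector of length less than $\frac12$.

\begin{lem}\label{lem:net}
Every subset $\fG'\subseteq\fG$ contains a set of at most $e^{n^5}$ lattices, called a \emph{net}, with the following property. Every $\Gamma\in\fG'$ equals $g\Gamma_0$ for some $\Gamma_0$ in the net and some matrix $g$ with $\|g-{\rm Id}\|_{\rm op}\le n^{-3}$.
\end{lem}

\begin{proof}
The unit ball of $\R^n$ has volume at least $(2/\sqrt n)^n$. By Minkowski's two theorems, a lattice in $\fG$ has covolume at least $n^{-n}$, and its last Euclidean minimum is at most $(2\sqrt n)^n$. Every lattice has a basis of vectors no longer than $n$ times its last minimum \cite[Chapter V]{Ca}. So our lattice has a basis matrix $M$ with columns of length at most $n^n$, and Cramer's rule gives $\|M^{-1}\|_{\rm op}\le n^{n^2+1}$.

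Divide the set of matrices with entries in $[-n^n,n^n]$ into cubes of side $n^{-2n^2}$. There are at most $e^{n^5}$ cubes. From each cube that contains such a basis matrix of a member of $\fG'$, pick one. If $M,M'$ are basis matrices in the same cube, then $\|M'M^{-1}-{\rm Id}\|_{\rm op}\le n^{2-n^2}\le n^{-3}$.
\end{proof}

The matrices $g$ will be applied only to points of length at most $n$. Such points move by at most $n^{-2}$.

\begin{lem}\label{lem:shifts}
There are points $z_1,\dots,z_N\in B$, with $N=2n^5$, such that the regions
\[R_i:=\{(w,x):\ \|w\|_\infty\le1-\tfrac1{2n},\ \ x\in z_i+B\}\]
have the following property. For every $\Gamma\in\fG$ there is $i$ with
\begin{equation}\label{eq:many}
\sum_{(w,x)\in\Gamma\cap R_i}f(w)\ge\frac{\beta}{200\cov\Gamma}.
\end{equation}
\end{lem}

\begin{proof}
Let $C:=(1-\frac1n)(Q\times B)$, so that $\vol C\ge\beta/4$. Fix $\Gamma_0$ in a net of $\fG$, and put $T:=\vol C/(4\cov\Gamma_0)$.

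For $p\in C$, the number $\#(\Gamma_0\cap(p+C))$ equals the number of points of $C$ that are congruent to $p$ modulo $\Gamma_0$. Projecting to the torus $\R^n/\Gamma_0$, we see that the set of $p\in C$ for which this number is less than $T$ has volume at most $T\cov\Gamma_0=\frac14\vol C$.

Call $z\in(1-\frac1n)B$ \emph{good} for $\Gamma_0$ if
\[\#\big(\Gamma_0\cap((a,z)+C)\big)\ge T\]
for at least half of the points $a\in(1-\frac1n)Q$. By Markov's inequality, a uniformly random $z$ is good with probability at least $\frac12$. Since $e^{n^5}2^{-N}<1$, we can choose $z_1,\dots,z_N$ so that every member of the net has a good point among them.

Now let $\Gamma=g\Gamma_0$, and let $z_i$ be good for $\Gamma_0$. For $a\in(1-\frac1n)Q$, the matrix $g$ maps $(a,z_i)+C$ into $\{(w,x)\in R_i:w\in a+Q\}$. The left side of \eqref{eq:many} equals
\[\int_Q\#\{(w,x)\in\Gamma\cap R_i:w\in a+Q\}\,da.\]
This is at least $T/8\ge\beta/(128\cov\Gamma_0)$. The lemma follows, since $\det g=1+O(n^{-2})$.
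\end{proof}

Define
\[Z:=n^{1/4}\conv\{\pm z_1,\dots,\pm z_N\},\qquad D:=Z+(1+\tfrac1n)B.\]
Urysohn's inequality says that the volume of a convex body in $\R^m$ is at most $\beta$ times the $m$-th power of the mean of its support function on the unit sphere. For $Z$ this mean is $O(n^{1/4}\sqrt{\log N/m})=o(1)$. Hence
\begin{equation}\label{eq:volumes}
\vol D\le e^{o(n)}\beta,\qquad\vol(2Z+\rho B)\le e^{o(n)}\rho^m\beta.
\end{equation}

\subsection{The lattice}
Siegel's theorem \cite{Si} says that the expected number of nonzero points of a random lattice in a Borel set is the volume of the set divided by the covolume. Apply it in $\R^m$ with covolume $4\vol(2Z+\rho B)$. By Markov's inequality there is a lattice $L\subseteq\R^m$ of this covolume such that
\begin{equation}\label{eq:L}
L\cap(2Z+\rho B)=\{0\},
\end{equation}
and such that the set $\calV:=(L\cap D)\setminus\{0\}$ has at most $2\vol D/\cov L$ elements. By \eqref{eq:volumes},
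\begin{equation}\label{eq:counts}
\#\calV\le e^{o(n)}\frac{\beta}{\cov L},\qquad\frac{\beta}{\cov L}\ge e^{-o(n)}\rho^{-m}.
\end{equation}

For $\psi\in(\R/\theta\Z)^k$ define
\[F(\psi):=\prod_{j=1}^k\big(1.03-\dist(\psi_j,\theta\Z)\big).\]
The mean of $F$ is $(1.03-\theta/4)^k\le0.8^k$. A uniformly random homomorphism $\varphi:L\to(\R/\theta\Z)^k$ is uniformly distributed at every nonzero vector. So we can fix $\varphi$ with
\begin{equation}\label{eq:phi}
\sum_{v\in\calV}F(\varphi(v))\le0.8^k\,\#\calV.
\end{equation}
Our lattice is
\[\Lambda:=\{(w,v):\ v\in L,\ w\in\varphi(v)+\theta\Z^k\},\qquad\cov\Lambda=\theta^k\cov L.\]

We say that $w\in\R^k$ is \emph{close} to $\psi$ if $\dist(w_j,\psi_j+\theta\Z)\le10^{-3}$ for every $j$. The next lemma explains the definition of $F$. It is the place where $\theta<1$ is used.

\begin{lem}\label{lem:fiber}
Let $Y\subseteq(-1,1)^k$ satisfy $\|w-w'\|_\infty\ge1$ for all distinct $w,w'\in Y$. Then $\sum_{w\in Y}f(w)\le1$. If every point of $Y$ is close to $\psi$, then $\sum_{w\in Y}f(w)\le F(\psi)$.
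\end{lem}

\begin{proof}
The cubes $w+Q$ with $w\in Y$ have disjoint interiors, which gives the first claim.

For the second, let $b_j\in(-\theta,0]$ represent $\psi_j$. Split $(-1,1)$ into the middle interval $[b_j-10^{-3},\,b_j+\theta+10^{-3}]$ and two outer intervals. All three have length less than $1$, so each of the resulting $3^k$ boxes contains at most one point of $Y$.

Let $w\in Y$. If $w_j$ lies in the middle interval, then
\[1-|w_j|\le1.001-\dist(\psi_j,\theta\Z).\]
If it lies in an outer interval, then $|w_j|\ge\theta-10^{-3}$, so $1-|w_j|\le0.011$. Summing over the boxes gives the bound $\prod_j(1.023-\dist(\psi_j,\theta\Z))\le F(\psi)$.
\end{proof}

\subsection{The body}
Let $v\in\calV$, and let $p_v$ be the point of $Z$ nearest to $v$. Write $v=p_v+d_v\nu_v$ with $|\nu_v|=1$ and $d_v>0$. By \eqref{eq:L} and the definition of $D$ we have $\rho<d_v\le1+\frac1n$. Define the linear functional
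\[\chi_v(x):=\frac{\langle\nu_v,x\rangle}{\langle\nu_v,v\rangle}.\]
The maximum of $\langle\nu_v,\cdot\rangle$ on $Z$ is attained at $p_v$, so for every $i$
\begin{equation}\label{eq:denominator}
\langle\nu_v,v\rangle\ge\rho+n^{1/4}|\langle\nu_v,z_i\rangle|.
\end{equation}
Note that $\chi_v(v)=1$ and $\chi_{-v}=-\chi_v$. We say that $v$ \emph{guards} a point $(w,x)$ if $\chi_v(x)\ge0.99$.

\begin{lem}\label{lem:guard}
Let $(w,x)\in R_i$.
\begin{enumerate}
\item For every $v\in\calV$ we have $\chi_v(x)\le1+2\cdot10^{-7}$.
\item If $v$ guards $(w,x)$, then $|x-z_i-\nu_v|\le0.2$.
\item At most one $v\in\calV$ guards $(w,x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x=z_i+y$ with $|y|\le1$. By \eqref{eq:denominator} we have $|\chi_v(z_i)|\le n^{-1/4}$ and $\chi_v(y)\le1/\rho$. This proves (1).

If $v$ guards the point, then $\langle\nu_v,y\rangle\ge\rho\,(0.99-n^{-1/4})\ge0.98$. Hence $|y-\nu_v|^2\le0.04$, which proves (2).

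If $v$ and $v'$ both guard the point, then $|\nu_v-\nu_{v'}|\le0.4$. Therefore $v-v'\in2Z+\frac12B$, and $v=v'$ by \eqref{eq:L}.
\end{proof}

A \emph{gap} of $v\in\calV$ is a pair $(j,b)$ with $j\in[k]$ and $b\in\varphi_j(v)+\theta\Z$, such that the interval $(b,b+\theta)$ meets $(-1,1)$. Each $v$ has at most $4k$ gaps. Choose a gap for every $v$, in such a way that if $v$ receives $(j,b)$ then $-v$ receives $(j,-b-\theta)$. Put
\[\tau_v(w):=10^{-3}\min\{w_j-b,\ b+\theta-w_j\}\]
and
\[K:=\{(w,x)\in[-1,1]^k\times D:\ \chi_v(x)\le1+\tau_v(w)\text{ for all }v\in\calV\}.\]
The functions $\tau_v$ are concave and $\tau_{-v}(w)=\tau_v(-w)$, so $K$ is convex and symmetric. On $[-1,1]^k$ we have $\tau_v\ge-0.002$. This has two consequences. First,
\begin{equation}\label{eq:core}
[-1,1]^k\times\tfrac12B\subseteq K.
\end{equation}
Second, every unguarded point of $R_i$ lies in $\inte K$.

\begin{lem}\label{lem:planted2}
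For every choice of gaps, the successive minima of $\Lambda$ with respect to $K$ satisfy $\lambda_1\cdots\lambda_n\ge\theta^k$. Consequently $\alpha(K)\ge\Delta(K)/\cov L$.
\end{lem}

\begin{proof}
Let $(w,v)\in\Lambda\cap K$ with $v\ne0$. Then $v\in\calV$, $\chi_v(v)=1$, and $\tau_v(w)\le0$. So the point is not in $\inte K$.

Thus $\Lambda\cap\inte K\subseteq\theta\Z^k\times\{0\}$, which gives $\lambda_{k+1}\ge1$. Since $K\subseteq[-1,1]^k\times\R^m$, it also gives $\lambda_1\ge\theta$.
\end{proof}

\subsection{Admissible lattices}
\begin{definition}
A vector $v\in\calV$ is \emph{exceptional} for a lattice $\Gamma$ if it guards a point $(w,x)\in\Gamma\cap\bigcup_iR_i$ for which $w$ is not close to $\varphi(v)$.
\end{definition}

This notion does not depend on the choice of gaps.

\begin{prop}\label{prop:gaps}
The gaps can be chosen so that every $\Gamma\in\fG$ that is admissible for $K$ has fewer than $n^7$ exceptional vectors.
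\end{prop}

\begin{proof}
Choose the gaps uniformly at random, independently for different pairs $\pm v$. Let $\fG'\subseteq\fG$ be the set of lattices with at least $n^7$ exceptional vectors, and let $\Gamma_0$ belong to a net of $\fG'$.

For each exceptional vector $v$ of $\Gamma_0$, fix a point $(w,x)$ as in the definition. Some coordinate of $w$ lies in a gap of $v$, at distance more than $10^{-3}$ from both ends. With probability at least $1/(4k)$ this gap is chosen, and then $\tau_v(w)>10^{-6}$. In that case we call $v$ \emph{successful}.

The exceptional vectors belong to at least $n^7/2$ different pairs. So the probability that none of them is successful is at most
\[\left(1-\frac1{4k}\right)^{n^7/2}\le e^{-n^6}.\]
By Lemma~\ref{lem:net}, the gaps can be chosen so that every member of the net has a successful vector.

Let $\Gamma=g\Gamma_0\in\fG'$. Let $v$ be successful for $\Gamma_0$, with point $(w,x)$. This point is nonzero because it is guarded, and it has the following properties.
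\begin{itemize}
\item By Lemma~\ref{lem:guard}(1), it satisfies the inequality indexed by $v$ with slack at least $8\cdot10^{-7}$.
\item By Lemma~\ref{lem:guard}(3), it satisfies all the other inequalities with slack at least $0.008$.
\item Its distance from the complement of $[-1,1]^k\times D$ is at least $\frac1{2n}$.
\end{itemize}
The functions $\chi_{v'}(x)-\tau_{v'}(w)$ are $2$-Lipschitz, and $g$ moves the point by at most $n^{-2}$. Hence $g(w,x)\in\inte K$, and $\Gamma$ is not admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Choose the gaps as in Proposition~\ref{prop:gaps}. By \eqref{eq:counts} and the choice of $k$ and $\rho$, the quantity
\[E:=0.8^k\,\frac{\beta}{\cov L}\]
grows exponentially in $n$. We claim that every lattice $\Gamma$ admissible for $K$ satisfies
\begin{equation}\label{eq:goal}
\cov\Gamma\ge e^{-o(n)}\,\frac{\beta}{E}=e^{-o(n)}\,1.25^k\cov L.
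\end{equation}
This is clear if $\cov\Gamma>1$. Otherwise $\Gamma\in\fG$ by \eqref{eq:core}, and Lemma~\ref{lem:shifts} provides an index $i$.

Every nonzero point of $\Gamma\cap R_i$ is guarded, since it is not in $\inte K$. Consider two distinct points $(w,x)$ and $(w',x')$ of $\Gamma\cap R_i$ that are guarded by the same $v$. By Lemma~\ref{lem:guard}(2) we have $|x-x'|\le0.4$. Their difference is not in $\inte K$, so \eqref{eq:core} gives $\|w-w'\|_\infty\ge1$.

Lemma~\ref{lem:fiber} now applies to the points guarded by $v$. They contribute at most $1$ to the sum in \eqref{eq:many}, and at most $F(\varphi(v))$ if $v$ is not exceptional. The origin contributes $1$. By \eqref{eq:phi} and \eqref{eq:counts},
\[\frac{\beta}{200\cov\Gamma}\le1+n^7+0.8^k\,\#\calV\le e^{o(n)}E.\]
This proves \eqref{eq:goal}.

By Lemma~\ref{lem:planted2} we get $\alpha(K)\ge e^{-o(n)}\,1.25^k$. Since $\log1.25>0.22$, this exceeds $\exp(2\cdot10^{-8}n)$ for large $n$.
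\end{proof}

\end{document}
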